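# Quantum de Finetti theorems for two-way LOCC and PPT measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $N$-extendible state on $A\otimes B$ is $\varepsilon$-close to a separable state under all PPT measurements once $N\ge C\varepsilon^{-12}\ln^3|A|$. This covers LOCC measurements with any number of rounds. Bounds polylogarithmic in the dimension were previously known for one-way LOCC but not for two-way LOCC. We also prove a multipartite version, which answers a question of Li and Smith. It follows that QMA with polynomially many unentangled proofs and a fully interactive LOCC verifier equals QMA, and that separability can be tested in the LOCC norm in quasipolynomial time. The proof follows the Barak–Kelner–Steurer approach to rounding sum-of-squares relaxations.

## 1. Introduction

All systems have finite dimension at least 2. The letters $C,c$ denote positive absolute constants, and $\varepsilon\in(0,1]$.

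On $\mathcal H_1\otimes\dots\otimes\mathcal H_\ell$, let $\Gamma_i$ denote transposition of the $i$th factor. Call a Hermitian operator $M$ **admissible** if $\|M\|\le1$ and $\|M^{\Gamma_i}\|\le 1$ for every $i$. Define
$$\|\Delta\|_{\rm PPT}=\max_{M\text{ admissible}}\operatorname{tr}(M\Delta).$$

If a measurement $\{\Pi,1-\Pi\}$ is implemented by local operations and any amount of classical communication (LOCC), both of its operators are separable. Then $0\le\Pi^{\Gamma_i}\le1$, so $2\Pi-1$ is admissible. The usual distinguishability norms therefore satisfy
$$\|\cdot\|_{\text{one-way LOCC}}\le\|\cdot\|_{\rm LOCC}\le\|\cdot\|_{\rm SEP}\le\|\cdot\|_{\rm PPT}\le\|\cdot\|_1 .$$

A state on $A\otimes B$ is **$N$-extendible** if it is a marginal of a state on $A\otimes B^{\otimes N}$ that is invariant under permutations of the copies of $B$.

### Previous results

**One-way LOCC.** Brandão, Christandl and Yard [3] proved that $N$-extendible states are $O(\sqrt{\ln|A|/N})$-close to separable states in the one-way LOCC norm. They deduced a quasipolynomial separability algorithm for that norm, and that two unentangled proofs checked by one-way LOCC give only QMA.

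An early version of [3] claimed their bound for the full LOCC norm. The argument was flawed, and the question was left open. Brandão and Harrow [4] and Li and Smith [12] extended the one-way results to many parties. Li and Smith asked whether their de Finetti theorem extends to "two-way LOCC or even separable measurements".

**Two-way LOCC, SEP and PPT.** To my knowledge, all previous de Finetti bounds in these norms require $N$ polynomial in the dimension. The best are the trace-norm theorems of Christandl, König, Mitchison and Renner [6] and their recent optimal form by Jeronimo, Wu and Xu [10]. The latter gives the fastest known algorithms, with running time $\exp(\tilde O(\sqrt d/\varepsilon))$ in local dimension $d$. In trace norm, polynomial dependence on the dimension is necessary, so these theorems cannot give a collapse to QMA.

### New results

**Theorem 1.** If $\rho_{AB}$ is $N$-extendible and $N\ge C\varepsilon^{-12}\ln^3|A|$, then $\|\rho-\sigma\|_{\rm PPT}\le\varepsilon$ for some separable state $\sigma$.

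The bound does not depend on $|B|$. An example in [3] shows that $N=\Omega(\ln|A|)$ is necessary for small constant $\varepsilon$.

**Theorem 2.** Suppose all local dimensions are at most $d$.

(a) Let $\omega$ be a state on $\bigotimes_{i=1}^\ell\mathcal H_i^{\otimes N}$ that is invariant under permuting the copies of each $\mathcal H_i$ separately. If $N\ge C\ell^{16}\varepsilon^{-14}\ln^5d$, its marginal on $\mathcal H_1\otimes\dots\otimes\mathcal H_\ell$ is within $\varepsilon$ of a fully separable state in PPT norm.

(b) Let $\omega$ be a permutation-invariant state on $\mathcal H^{\otimes n}$. If $n\ge C\ell^{34}\varepsilon^{-31}\ln^5d$, its $\ell$-party marginal is within $\varepsilon$ of a mixture $\int\sigma^{\otimes\ell}d\mu(\sigma)$ in PPT norm.

For a measurement class $\mathsf M$, let $\mathsf{QMA}^{\mathsf M}(\mathrm{poly})$ be QMA with polynomially many unentangled proofs, where the verifier's efficiently implemented measurement $\{\Pi,1-\Pi\}$ lies in $\mathsf M$.

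**Corollary 3.** $\mathsf{QMA}^{\rm LOCC}(\mathrm{poly})=\mathsf{QMA}^{\rm SEP}(\mathrm{poly})=\mathsf{QMA}^{\rm PPT}(\mathrm{poly})=\mathsf{QMA}$. More generally, a protocol with unentangled proofs and inverse-polynomial gap can be simulated in QMA whenever $\max_i\|\Pi^{\Gamma_i}\|$ is polynomially bounded.

**Corollary 4.** In time $\exp(O(\varepsilon^{-12}\ln^3|A|\ln|B|))$, up to a factor polynomial in the input length, one can:

- approximate $h_{\rm Sep}(M)=\max_{\sigma\text{ separable}}\operatorname{tr}(M\sigma)$ to within $\varepsilon$, for admissible $M$;
- approximate the PPT distance from a given state to the separable states to within $\varepsilon$;
- distinguish separable states from states that are $\varepsilon$-far from separable in LOCC norm.

**Corollary 5.** If $\rho_{AB}$ has PPT distance $\Delta$ from the separable states, its squashed entanglement satisfies
$$E_{\rm sq}(\rho)\ge \frac{c\,\Delta^{26}}{\ln^6\min(|A|,|B|)}.$$

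**What is not proved.** The dimension-free entropy inequality asked for in [3] remains open. Corollary 5 replaces the previous polynomial loss in the dimension [3, 14] by a polylogarithmic one. Our exponents are also larger than those known for one-way LOCC.

Corollary 3 does not decide whether $\mathsf{QMA}(2)=\mathsf{QMA}$. Harrow and Montanaro [9] showed that the *accepting* operator of a QMA(2) verifier may be assumed separable. We show that the class collapses when the rejecting operator is separable too.

### Method

Barak, Kelner and Steurer [1] round a relaxation by first designing a *combining algorithm* for true distributions over solutions, and then lifting its analysis to pseudodistributions. For nonnegative tensors, they pass to a square-root embedding and reweight until a mutual information is small. A Hellinger inequality then shows that the rounded solution is good.

We treat a symmetric extension as a pseudodistribution over states $\sigma$ of $B$. Let $L$ be the objective. Against a fixed $\sigma$, a nearly optimal state of $A$ is a Gibbs state of $L_\sigma=\operatorname{tr}_B[L(1\otimes\sigma)]$. Its unnormalized *square root* is essentially the low-degree polynomial $(1+\theta L_\sigma)^r$. Our combining algorithm conditions until this square root is concentrated in Hilbert–Schmidt norm, and then outputs the normalized square of its mean.

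In the lifted argument, the polynomial becomes the operator $\prod_{j\le r}(1+\theta L_{AB_j})$. The main new step is that an extremal operator of this form barely changes when it is evaluated on fresh copies of $B$ (Lemmas 10 and 11).

Several other ideas are borrowed. Conditioning by measurement follows [4]. Rounding from an extremal object appears in a different form in [10]. The long product and its truncation were suggested by the chain derivations and row pruning of Kothari and Manohar [11]. Lemma 11 is a reflection argument in the style of chessboard estimates.

## 2. Preliminaries

Let $d=|A|$, and let $\Gamma$ denote transposition on $A$. For a bipartite operator, the two partial transposes have the same norm. Fix a state $\omega$ on $A\otimes B^{\otimes N}$ that is invariant under permutations of the copies of $B$. For an operator $L$ on $A\otimes B$, write $L_j$ for $L$ acting on $A$ and copy $j$.

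**Reweightings.** For $n\le N$, let $\mathcal R_n$ be the set of normalized states on $B^{\otimes n}$ of the form
$$\operatorname{tr}_{n+1,\dots,N}\big[(1\otimes E)\,\omega_{B^N}\big],$$
where $E\ge0$ acts on the last $N-n$ copies. These states are permutation invariant. The set $\mathcal R_n$ is compact, because $E$ may be restricted to the support of the corresponding marginal, where normalization bounds it. If we measure $j$ copies of a state in $\mathcal R_n$ and condition on an outcome, or discard them, we obtain a state in $\mathcal R_{n-j}$.

**A seminorm.** For a state $\rho$ on $B^{\otimes n}$ and operators $U,W$ on $A\otimes B^{\otimes n}$, put
$$\langle U,W\rangle_\rho=\operatorname{tr}[(1_A\otimes\rho)U^*W],\qquad \|W\|_\rho^2=\langle W,W\rangle_\rho .$$
Fix a Hilbert–Schmidt orthonormal basis $e_1,\dots,e_{d^2}$ of Hermitian operators on $A$, and write $W=\sum_ae_a\otimes W_a$. Then $\langle U,W\rangle_\rho=\sum_a\operatorname{tr}(\rho\,U_a^*W_a)$.

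**Lemma 6.**

1. $\|UW\|_\rho\le\|U\|\,\|W\|_\rho$.
2. If $U$ and $W$ use disjoint sets of copies of $B$, then $\operatorname{tr}_A(UW)=\operatorname{tr}_A(WU)$.
3. If $W$ does not use copy $j$, then $\|WL_j\|_\rho\le\|L^\Gamma\|\,\|W\|_\rho$.

*Proof.* Let $\Psi$ purify $\rho$, and let $\Phi=\sum_i|ii\rangle\in A\otimes\bar A$. Then $\|W\|_\rho=\|W(\Phi\otimes\Psi)\|$, which gives (1).

For (2), $\operatorname{tr}_A(UW)=\sum_aU_aW_a$, and $U_a$ commutes with $W_a$.

For (3), $L_j(\Phi\otimes\Psi)=\tilde L(\Phi\otimes\Psi)$, where $\tilde L$ is $L^\Gamma$ acting on $\bar A$ and copy $j$. The operator $\tilde L$ commutes with $W$. ∎

We also need a form of Buchholz's moment bound [5].

**Lemma 7.** Let $Z_a$ be Hermitian operators with $T=\sum_aZ_a^2\le K$. Put $Z(g)=\sum_ag_aZ_a$, where the $g_a$ are independent standard real Gaussians. Then for every integer $p\ge1$,
$$\mathbb E\,Z(g)^{2p}\le(2p-1)!!\,K^{p-1}\,T.$$

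*Proof.* By Wick's formula, the left side is a sum over the $(2p-1)!!$ pairings of the factors. Let $\mathcal Cv=\sum_a|a\rangle\otimes Z_av$. Then $\|\mathcal C\|\le\sqrt K$ and $\|\mathcal Cv\|^2=\langle v,Tv\rangle$.

Read the term of a pairing from right to left. Opening a pair applies $\mathcal C$ and creates an index register. Closing the pair applies $\mathcal C^*$ using that register. The first of these $2p$ maps is $\mathcal C$ and the last is $\mathcal C^*$. So the term's quadratic form at $v$ has modulus at most $K^{p-1}\langle v,Tv\rangle$. ∎

## 3. A stable square root

Fix $0<\delta\le1/100$ and set
$$k=\Big\lceil\big(32\,\delta^{-2}\ln d\big)^2\Big\rceil,\qquad \theta=\frac{\delta}{4\sqrt k},\qquad K=\frac4{\delta^2}.$$
Then $16k\theta^2=\delta^2$ and $1/k\le\theta$.

A *block* is an ordered set of $k$ copies of $B$. For an operator $Z$ on $A\otimes B^{\otimes k}$, we write $Z^{(1)},Z^{(2)},\dots$ for $Z$ acting on $A$ and on disjoint blocks. We write $L_*$ for $L$ acting on $A$ and a spare copy outside the blocks in use.

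**Proposition 8.** Let $L$ be admissible with $\operatorname{tr}(L_1\omega)\ge\delta$, and let $N\ge k^{3/2}+2k+1$. Then there are $n\ge N-k^{3/2}$, a state $\rho\in\mathcal R_n$, and a Hermitian operator $Z$ on $A\otimes B^{\otimes k}$ such that:

- (a) $T:=\operatorname{tr}_AZ^2=\sum_aZ_a^2\le K$;
- (b) $0.9\le\|Z\|_\rho\le1$;
- (c) $\|Z^{(1)}-Z^{(2)}\|_\rho\le9\delta$;
- (d) $\langle Z,L_*Z\rangle_\rho\ge-13\delta$.

The rest of this section proves the proposition. Define two Hermitian *letters*
$$X=1+\theta L,\qquad Y=L/2 .$$
A *word* is a string of at most $k$ letters, possibly empty. A *placement* of a word is the ordered product of its letters, with each letter acting on $A$ and on its own distinct copy of $B$. For permutation-invariant $\rho$, all placements of a word have the same seminorm. For $k\le n\le N$, let
$$V_n=\max\{\|W\|_\rho:\ \rho\in\mathcal R_n,\ W\text{ a placement of a word}\}.$$

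### 3.1 Growth

**Lemma 9.** $\sqrt d<V_n\le\sqrt d\,e^{\theta k}$.

*Proof.* The upper bound follows from Lemma 6(1) and $\|1\|_\rho=\sqrt d$.

For the lower bound, let $\Omega_0$ purify $\omega$ and put $\Omega_j=X_j\cdots X_1\Omega_0$. Let $\langle\cdot\rangle_j$ denote expectation in the normalized vector $\Omega_j$. The reduced state on $A$ and the copies after $j$ is symmetric in those copies. Put $\lambda_j=\langle L_{j+1}\rangle_j$, so that $\lambda_0\ge\delta$.

For $j<k$, let $\gamma=\operatorname{Re}\langle L_{j+1}L_{j+2}\rangle_j-\lambda_j^2$. The variance of $\sum_{i>j}L_i$ is nonnegative, and each summand has variance at most 1. Hence
$$\gamma\ge-\frac1{N-j-1}\ge-\frac1k\ge-\theta .$$
It follows that
$$\lambda_{j+1}-\lambda_j=\frac{\langle X_{j+1}(L_{j+2}-\lambda_j)X_{j+1}\rangle_j}{\langle X_{j+1}^2\rangle_j}\ge\frac{2\theta\gamma-2\theta^2}{\langle X_{j+1}^2\rangle_j}\ge-8\theta^2 .$$
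So $\lambda_j\ge\delta-8k\theta^2\ge\delta/2$ for all $j\le k$. By Cauchy–Schwarz, $\|\Omega_{j+1}\|\ge(1+\theta\lambda_j)\|\Omega_j\|$. Therefore
$$\|\Omega_k\|\ge e^{k\theta\delta/4}=e^{\delta^2\sqrt k/16}\ge d^2 .$$

Averaging $\omega$ over conjugation by the $d^2$ Weyl operators on $A$ shows that $\omega\le d\,(1_A\otimes\omega_{B^N})$. Thus $\|X_k\cdots X_1\|_{\omega_{B^N}}\ge d^{3/2}$. The $n$-copy marginal of $\omega$ lies in $\mathcal R_n$, so $V_n\ge d^{3/2}$. ∎

Since $2^{\sqrt k}>e^{\theta k}$, the sequence $V_N,V_{N-k},V_{N-2k},\dots$ cannot double at each of its first $\lceil\sqrt k\rceil$ steps. We may therefore fix $n\ge N-k^{3/2}$ with
$$V_{n-k}\le2V_n. \tag{1}$$
Note that $n\ge2k+1$. Write $V=V_n$, and fix a state $\rho\in\mathcal R_n$ and a word $w$ that attain $V$. By Lemma 9, $w$ is nonempty.

### 3.2 The extremal word

**Lemma 10.** Let $J$ be a set of positions at which $w$ has the letter $X$. Let $W$ be a placement of $w$. Let $W'$ be the placement obtained by moving the letters in $J$ to distinct copies not used by $W$. Then $\|W-W'\|_\rho\le\delta V$.

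*Proof.* For $s\in\{\pm1\}^J$, let $f(s)$ be the placement in which position $j\in J$ uses its old or its new copy according to $s_j$. By permutation invariance, $\|f(s)-f(-s)\|_\rho=\|W-W'\|_\rho$ for every $s$.

Let $s^j$ be $s$ with coordinate $j$ flipped. Since $X_i-X_{i'}=2\theta(Y_i-Y_{i'})$, the operator $f(s)-f(s^j)$ is $2\theta$ times a difference of two placements of a word. Its seminorm is therefore at most $4\theta V$. Fourier expansion gives Enflo's inequality [7]:
$$\mathbb E\|f(s)-f(-s)\|_\rho^2=4\sum_{|S|\text{ odd}}\|\hat f(S)\|_\rho^2\le4\sum_S|S|\,\|\hat f(S)\|_\rho^2=\sum_{j\in J}\mathbb E\|f(s)-f(s^j)\|_\rho^2 .$$
The right side is at most $16k\theta^2V^2=\delta^2V^2$. ∎

**Lemma 11.** The word $w$ does not contain the letter $Y$.

*Proof.* Suppose it does. Write $w=X^a\,v\,X^b$, where the string $v$ begins and ends with $Y$. Take placements
$$W=U\,W_v\,D,\qquad W'=U'\,W_v\,D'$$
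that share the placement $W_v$ of $v$ and otherwise use disjoint copies. By Lemma 10,
$$\operatorname{Re}\langle W,W'\rangle_\rho\ge(1-\delta^2/2)V^2. \tag{2}$$

By Lemma 6(2),
$$\operatorname{tr}_A(W^*W')=\operatorname{tr}_A\big[W_v^*\,(U^*U')\,W_v\,(D'D^*)\big].$$
Here $U^*U'$ is a product of $2a$ letters $X$, and $D'D^*$ is a product of $2b$ letters $X$. All these letters act on distinct copies.

Cut the two products at any positions, writing $U^*U'=U_1^*U_2$ and $D'D^*=D_2D_1^*$. Moving $D_1^*$ to the front by Lemma 6(2) gives
$$\langle W,W'\rangle_\rho=\langle U_1W_vD_1,\ U_2W_vD_2\rangle_\rho .$$
Choose the cuts so that the two operators on the right are placements of
$$\begin{cases}v\,X^{a+b}\ \text{ and }\ X^{2a}\,v\,X^{b-a}&\text{if }a\le b,\\[2pt] X^{a+b}\,v\ \text{ and }\ X^{a-b}\,v\,X^{2b}&\text{if }a>b.\end{cases}$$

These strings have the same length as $w$, so they are words. In each case the second has seminorm at most $V$. The first begins or ends with $Y=L/2$. Removing that letter, by Lemma 6(1) or Lemma 6(3) respectively, shows that its seminorm is at most $V/2$. So $|\langle W,W'\rangle_\rho|\le V^2/2$, contradicting (2). ∎

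This is the only place where the bound on $\|L^\Gamma\|$ is used.

We now know that $w=X^r$ with $1\le r\le k$. Let $G$ be a placement of $w$ within a block. Then $G^*$ is also a placement of $w$. By Lemma 10, any two placements of $w$ in disjoint blocks are within $\delta V$ of each other.

Write $G=X_jG_0$, where $G_0$ is a placement of $X^{r-1}$. Since $\|G_0\|_\rho\le V$,
$$V^2=\|G_0+\theta L_jG_0\|_\rho^2\le V^2+2\theta\langle G_0,L_jG_0\rangle_\rho+\theta^2V^2 .$$
By symmetry, $\langle G_0,L_*G_0\rangle_\rho\ge-\theta V^2/2$. Also $\|G-G_0\|_\rho\le\theta V$. Hence
$$\langle G,L_*G\rangle_\rho\ge-3\theta V^2\ge-\delta V^2. \tag{3}$$

### 3.3 Truncation

Put $H=(G+G^*)/(2V)$. The preceding paragraphs and the triangle inequality give
$$\|H\|_\rho\le1,\qquad\|H^{(1)}-G^{(2)}/V\|_\rho\le\delta,\qquad\|H^{(1)}-H^{(2)}\|_\rho\le\delta. \tag{4}$$
By (1), $\|H\|_\tau\le2$ for every $\tau\in\mathcal R_{n-k}$.

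Let $R=\sum_aH_a^2$. Let $P$ be the spectral projection of $R$ onto $[0,K]$, and let $Q=1-P$. Define
$$Z=PHP .$$
Then $\sum_aZ_a^2\le PRP\le K$, which is (a).

In the next computation, $H,Z,Q$ refer to block 1, and $H'=H^{(2)}$. By Markov's inequality, $\operatorname{tr}(\rho Q)\le1/K$. If this probability is nonzero, conditioning on $Q$ gives a state in $\mathcal R_{n-k}$. So
$$\|QH'\|_\rho^2=\operatorname{tr}[\rho\,(Q\otimes R)]\le4/K=\delta^2 .$$
With (4), this gives $\|QH\|_\rho\le2\delta$.

Let $u=\|HQ\|_\rho$. Since $P$ commutes with $R$,
$$\|Z\|_\rho^2\le\operatorname{tr}(\rho PRP)=\|H\|_\rho^2-u^2 .$$
We have $H-Z=QH+HQ-QHQ$, and we bound the inner product of each term with $H'$:

- $|\langle QH,H'\rangle_\rho|=|\langle QH,QH'\rangle_\rho|\le2\delta^2$.
- $\langle HQ,H'\rangle_\rho=\sum_a\operatorname{tr}[\rho\,(QH_a\otimes H_a)]$ is the complex conjugate of $\langle QH,H'\rangle_\rho$.
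- $|\langle QHQ,H'\rangle_\rho|=|\langle HQ,QH'\rangle_\rho|\le u\delta$.

Therefore
$$\|Z-H'\|_\rho^2\le\|H-H'\|_\rho^2-u^2+2\operatorname{Re}\langle H-Z,H'\rangle_\rho\le9\delta^2+2u\delta-u^2\le10\delta^2 .$$
So $\|Z^{(1)}-H^{(2)}\|_\rho\le4\delta$, and likewise with the blocks exchanged. With (4), this gives (c) and
$$\|Z^{(1)}-G^{(2)}/V\|_\rho\le6\delta .$$
Since $\|G/V\|_\rho=1$ and $\|Z\|_\rho\le1$, we obtain (b). Finally, (3) gives $\langle Z,L_*Z\rangle_\rho\ge-\delta-2\cdot6\delta$, which is (d). This proves Proposition 8. ∎

## 4. Rounding by conditioning, and Theorem 2

We now replace the operator-valued square root $Z$ by an ordinary matrix. The argument is the conditioning and Hellinger step of [1, Section 3].

**Proposition 12.** There is an integer $N_0=O(\varepsilon^{-14}\ln^4|A|\ln|B|)$ with the following property. If $N>N_0$ and $M$ is admissible, there are a state $\alpha$ on $A$ and a state $\tau\in\mathcal R_{N-N_0}$ with
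$$\operatorname{tr}[M(\alpha\otimes\tau_{B_1})]\ge\operatorname{tr}(M_1\omega)-\varepsilon .$$

*Proof.* Let $\lambda=\operatorname{tr}(M_1\omega)$ and $\delta=\varepsilon/165$, and put
$$L=(M-\lambda+3\delta)/3. \tag{5}$$
Then $L$ is admissible and $\operatorname{tr}(L_1\omega)=\delta$. Set
$$m=\lceil48\,\delta^{-6}k\ln|B|\rceil,\qquad N_0=\lceil k^{3/2}\rceil+(m+1)k+1 .$$
Take $\rho$ and $Z$ from Proposition 8. The state $\rho$ has room for $m+1$ blocks and a spare copy.

*Conditioning.* For $i=2,\dots,m+1$, draw an independent standard Gaussian vector $g^i$. Measure $Z(g^i)=\sum_ag^i_aZ_a$ on block $i$, and call the outcome $y_i$.

The mutual information between block 1 and this entire classical record is at most $k\ln|B|$. By the chain rule, some index $i$ satisfies
$$I(\text{block 1}:y_i\mid z,g^i)\le k\ln|B|/m,\qquad\text{where } z=(g^j,y_j)_{2\le j<i}.$$
Now measure the same observable $Z(g^i)$ on block 1, with outcome $y$. By data processing, $I(y:y_i\mid z,g^i)\le k\ln|B|/m$.

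*The Hellinger bound.* Let $p$ be the law of $(z,g^i,y,y_i)$. Let $q$ be the law with the same distribution of $(z,g^i)$ and the same conditional marginals, but with $y$ and $y_i$ conditionally independent. Then
$$\int(\sqrt p-\sqrt q)^2\le D(p\|q)\le k\ln|B|/m .$$
By Lemma 7, (a) and (b), both $y$ and $y_i$ have fourth moment at most $3K$. So $yy_i$ has second moment at most $3K$ under both $p$ and $q$. Writing $p-q=(\sqrt p-\sqrt q)(\sqrt p+\sqrt q)$ and applying Cauchy–Schwarz,
$$|\mathbb E_p\,yy_i-\mathbb E_q\,yy_i|\le\sqrt{12Kk\ln|B|/m}\le\delta^2. \tag{6}$$

*Rounding.* Let $\rho_z$ be the state, given $z$, of the copies outside blocks $2,\dots,i-1$. It is a reweighting, so it is permutation invariant. Define a Hermitian matrix on $A$ by
$$S_z=\sum_a\operatorname{tr}(\rho_zZ_a)\,e_a .$$
Then $\mathbb E_p\,yy_i=\langle Z^{(1)},Z^{(2)}\rangle_\rho$ and $\mathbb E_q\,yy_i=\mathbb E_z\operatorname{tr}S_z^2$. By (6) and (c),
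$$\mathbb E_z\|Z-S_z\|_{\rho_z}^2=\|Z\|_\rho^2-\mathbb E_z\operatorname{tr}S_z^2\le\tfrac12(9\delta)^2+\delta^2\le(7\delta)^2 .$$
With (b), this gives $\frac12\le\mathbb E_z\operatorname{tr}S_z^2\le1$.

In the seminorm $(\mathbb E_z\|\cdot\|_{\rho_z}^2)^{1/2}$, both $Z$ and $S_z$ have size at most 1, and their distance is at most $7\delta$. Let $\sigma_z$ be the one-copy marginal of $\rho_z$. By (d),
$$\mathbb E_z\operatorname{tr}[L(S_z^2\otimes\sigma_z)]=\mathbb E_z\langle S_z,L_*S_z\rangle_{\rho_z}\ge-13\delta-14\delta=-27\delta .$$
So for some $z$ with $S_z\ne0$, the state $\alpha=S_z^2/\operatorname{tr}S_z^2$ satisfies $\operatorname{tr}[L(\alpha\otimes\sigma_z)]\ge-54\delta$. By (5),
$$\operatorname{tr}[M(\alpha\otimes\sigma_z)]\ge\lambda-165\delta=\lambda-\varepsilon .$$
Let $\tau$ be the marginal of $\rho_z$ on $N-N_0$ copies. ∎

**Proof of Theorem 2(a).** Fix an admissible $M$. Apply Proposition 12 with error $\varepsilon/\ell$. Take $A$ to be one copy of $\mathcal H_1$, and let the $j$th copy of $B$ consist of the $j$th copies of $\mathcal H_2,\dots,\mathcal H_\ell$. This gives states $\alpha_1$ and $\tau$.

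The state $\tau$ is still invariant under permuting each party's remaining copies separately. Indeed, those permutations preserve $\omega$ and commute with the reweighting operator $E$.

The operator $M'=\operatorname{tr}_1[(\alpha_1\otimes1)M]$ is admissible on parties $2,\dots,\ell$. Indeed, the map $M\mapsto M'$ is a contraction that commutes with $\Gamma_2,\dots,\Gamma_\ell$.

We can therefore repeat the step with $M'$ and $\tau$. After $\ell-1$ steps we have a product state whose value on $M$ is at least that of $\omega$ minus $\varepsilon$. Each step uses $O((\ell/\varepsilon)^{14}\,\ell\ln^5d)$ copies.

The admissible operators and the fully separable states are compact convex sets. By the minimax theorem, one separable state works for all admissible $M$. ∎

**Proof of Theorem 2(b).** Let $t=\lceil2\ell^2/\varepsilon\rceil$. Take $N$ from part (a) for $t$ parties and error $\varepsilon/2$. The hypothesis ensures $n\ge tN$. Grouping the systems into $t$ groups of $N$ shows that the $t$-party marginal of $\omega$ is within $\varepsilon/2$ of a fully separable state.

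Given an admissible $M$ on $\ell$ parties, let $\bar M$ be its average over all ordered choices of $\ell$ distinct parties out of $t$. Then $\bar M$ is admissible and has the same expectation in $\omega$ as $M$. So this expectation is at most $\operatorname{tr}[\bar M(\alpha_1\otimes\dots\otimes\alpha_t)]+\varepsilon/2$ for some states $\alpha_i$.

Put $\sigma=\frac1t\sum_i\alpha_i$. Sampling $\ell$ indices with and without replacement gives distributions at $\ell_1$ distance at most $\ell^2/t\le\varepsilon/2$. Hence the expectation of $M$ in $\omega$ is at most $\operatorname{tr}(M\sigma^{\otimes\ell})+\varepsilon$. The minimax theorem finishes the proof. ∎

## 5. Removing the dependence on $|B|$: Theorem 1

We replace the conditioning step by the following result. A *one-way observable* is an operator $\int F(dx)\otimes O_x$, where $F$ is a POVM on the first system and each $O_x$ is Hermitian with $\|O_x\|\le1$.

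**Theorem BCY** ([3, Corollary 2]; see also [13]). If $\xi$ is a state on $\tilde A\otimes\tilde B$ that is $m$-extendible on $\tilde B$, there is a separable state $\sigma$ such that every one-way observable $O$ satisfies
$$|\operatorname{tr}O(\xi-\sigma)|\le C\sqrt{\ln|\tilde A|/m}.$$

The result holds for either direction of communication, because it is derived from squashed entanglement, which is symmetric in the two systems.

**Proof of Theorem 1.** Let $\omega$ be a symmetric extension of the given state. Fix an admissible $M$ and put $\lambda=\operatorname{tr}(M_1\omega)$. By minimax, it suffices to find a product state on which $M$ has value at least $\lambda-\varepsilon$.

Let $\delta=\varepsilon/600$ and define $L$ by (5). Let $\tilde A$ have orthonormal basis $|0\rangle,|1\rangle,\dots,|d^2\rangle$. Choose $m\ge2$ with $m=O(\delta^{-8}\ln d)$ so that the error in Theorem BCY is at most $\delta^2/K$. We may assume
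$$N\ge k^{3/2}+m(k+1),$$
since the right side is $O(\delta^{-12}\ln^3d)$.

Take $\rho$ and $Z$ from Proposition 8. Form $m$ disjoint groups, each consisting of a block and its own spare copy. Let $\tilde B$ denote one group.

*An auxiliary state.* Let $\Psi$ purify $\rho$, put $\bar Z=\frac1m\sum_iZ^{(i)}$, and define
$$\Xi=|0\rangle\otimes\Psi+\sum_{a\ge1}|a\rangle\otimes\bar Z_a\Psi .$$
Then $1\le\|\Xi\|^2\le2$. The reduced state of $\Xi$ on $\tilde A$ and the $m$ groups is invariant under permuting the groups. So its normalized marginal $\xi$ on $\tilde A\otimes\tilde B$ is $m$-extendible. Let $\sigma$ be the separable state given by Theorem BCY.

Consider three observables on $\tilde A\otimes\tilde B$:
$$O_1=|0\rangle\langle0|\otimes T,\qquad O_2=|0\rangle\langle0|\otimes\operatorname{tr}_A(ZL_*Z),$$
$$O_3=\sum_{a\ge1}\big(\langle0|\otimes Z_a-\langle a|\otimes1\big)^*\big(\langle0|\otimes Z_a-\langle a|\otimes1\big).$$
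Their expectations in the unnormalized vector $\Xi$ are $\|Z\|_\rho^2$, $\langle Z,L_*Z\rangle_\rho$ and $\|Z^{(1)}-\bar Z\|_\rho^2$. So Proposition 8 gives
$$0.4\le\operatorname{tr}\xi O_1\le1,\qquad\operatorname{tr}\xi O_2\ge-13\delta,\qquad\operatorname{tr}\xi O_3\le81\delta^2. \tag{7}$$

*Passing from $\xi$ to $\sigma$.* Since $-T\le\operatorname{tr}_A(ZL_*Z)\le T\le K$, both $O_1/K$ and $O_2/K$ are one-way observables. So the expectations of $O_1$ and $O_2$ change by at most $\delta^2$. Next,
$$O_3=O_1+(1-|0\rangle\langle0|)\otimes1-\Lambda,\qquad \Lambda=\sum_{a\ge1}\big(|0\rangle\langle a|+|a\rangle\langle0|\big)\otimes Z_a .$$
The middle term is also a one-way observable.

To handle $\Lambda$, let $v_g=|0\rangle+\sum_ag_a|a\rangle$ for a standard Gaussian vector $g$. Then $\mathbb E|v_g\rangle\langle v_g|=1$, so these operators form a POVM. Moreover,
$$\Lambda=\mathbb E\,|v_g\rangle\langle v_g|\otimes Z(g).$$
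Split $Z(g)=Z_\le(g)+Z_>(g)$ according to whether an eigenvalue has modulus at most $K$. The part of $\Lambda$ coming from $Z_\le$ is $K$ times a one-way observable.

The function $Z_>$ is odd in $g$. So the remaining part of $\Lambda$ equals
$$\sum_a(|0\rangle\langle a|+|a\rangle\langle0|)\otimes J_a,\qquad J_a=\mathbb E\,g_aZ_>(g),$$
and has norm $\|\sum_aJ_a^2\|^{1/2}$. By Bessel's inequality and Lemma 7,
$$\sum_aJ_a^2\le\mathbb E\,Z_>(g)^2\le K^{-6}\,\mathbb E\,Z(g)^8\le105K^{-2}\le(3\delta^2)^2 .$$
Thus the expectation of $O_3$ changes by at most $3\delta^2+2\cdot3\delta^2$. From (7),
$$\tfrac13\le\operatorname{tr}\sigma O_1\le1+\delta^2,\qquad\operatorname{tr}\sigma O_2\ge-14\delta,\qquad\operatorname{tr}\sigma O_3\le(10\delta)^2. \tag{8}$$

*Rounding.* Write $\sigma=\mathbb E_z|x_z\rangle\langle x_z|\otimes\tau_z$, with $x_z=c_z|0\rangle+\sum_as_{z,a}|a\rangle$. Put $S_z=\sum_as_{z,a}e_a$. The three expectations in (8) are, in order,
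$$\mathbb E_z\|c_zZ\|_{\tau_z}^2,\qquad\mathbb E_z\langle c_zZ,L_*c_zZ\rangle_{\tau_z},\qquad\mathbb E_z\|c_zZ-S_z\|_{\tau_z}^2 .$$
Let $\beta_z$ be the marginal of $\tau_z$ on the spare copy. The triangle and Cauchy–Schwarz inequalities give
$$\mathbb E_z\operatorname{tr}S_zS_z^*\ge(3^{-1/2}-10\delta)^2\ge\tfrac15$$
and
$$\mathbb E_z\operatorname{tr}[L(S_zS_z^*\otimes\beta_z)]=\mathbb E_z\langle S_z,L_*S_z\rangle_{\tau_z}\ge-14\delta-10\delta\big(2\sqrt{1+\delta^2}+10\delta\big)\ge-36\delta .$$
So $L$ has value at least $-180\delta$ on some product state. By (5), $M$ has value at least $\lambda-543\delta\ge\lambda-\varepsilon$ on that state. ∎

## 6. Proofs of the corollaries

**Corollary 3.** QMA is contained in each class, since the verifier may ignore all proofs but one.

Conversely, consider a protocol with $\ell$ proofs of $q$ qubits each, accepting operator $\Pi$, soundness $s$ and completeness $s+\gamma$. Suppose $\|\Pi^{\Gamma_i}\|\le R$ for all $i$, where $R\ge1$. Assume that $\ell,q,R$ and $1/\gamma$ are polynomially bounded. For LOCC, SEP and PPT verifiers we may take $R=1$.

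Let $N$ be the least power of two that satisfies Theorem 2(a) with $\varepsilon=\gamma/(2R)$ and $d=2^q$. Then $N$ is polynomially bounded. The new verifier receives a single witness with $N$ registers for each original proof. It selects one register for each proof, independently and uniformly, and runs the original verifier on them.

Copies of the honest proofs give completeness $s+\gamma$. For soundness, the acceptance probability does not change if the witness is symmetrized over each party's registers. Since $\Pi/R$ is admissible, Theorem 2(a) bounds this probability by $s+R\varepsilon=s+\gamma/2$. Standard QMA amplification [15] completes the proof. ∎

**Corollary 4.** Take $N$ from Theorem 1 with error $\varepsilon/4$. Every separable state is $N$-extendible, and every $N$-extendible state is within $\varepsilon/4$ of a separable state.

The maximum of $\operatorname{tr}(M\rho)$ over $N$-extendible $\rho$ is the largest eigenvalue of $\frac1N\sum_jM_j$. This matrix has dimension $|A||B|^N$, which gives the first claim.

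By duality,
$$\|\Delta\|_{\rm PPT}=\min\{\|\Delta_1\|_1+\|\Delta_2^\Gamma\|_1:\ \Delta=\Delta_1+\Delta_2\}.$$
So the PPT distance to the $N$-extendible states is the value of a semidefinite program of size polynomial in $|A||B|^N$. This gives the second claim. The third follows from $\|\cdot\|_{\rm LOCC}\le\|\cdot\|_{\rm PPT}$. ∎

**Corollary 5.** Li and Winter [14, Theorem 1], using the Fawzi–Renner inequality [8], proved that for every $N$ there is an $N$-extendible state $\rho'$ with
$$\|\rho-\rho'\|_1\le(N-1)\sqrt{2\ln2\cdot E_{\rm sq}(\rho)} .$$
Assume $\Delta>0$, and take $N=O(\Delta^{-12}\ln^3|A|)$ from Theorem 1 with $\varepsilon=\Delta/2$. Then $\Delta/2\le N\sqrt{2\ln2\cdot E_{\rm sq}(\rho)}$. This gives the bound with $|A|$. Exchanging the two systems gives it with $|B|$. ∎
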